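\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem,a4wide}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{tikz}
\usetikzlibrary{cd}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\Bern}{\mathfrak{b}}
\newcommand{\dnabla}{\overline{\nabla}}
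\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}

\title[Mean-field limit of annihilating Coulomb charges]{Mean-field limit of annihilating Coulomb charges via the Scharfetter--Gummel scheme and\\ Langevin's recombination law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Brownian point charges of both signs in $\R^d$, $d\ge2$, which interact through the Coulomb force without cut-off and annihilate when they collide. For independent initial positions with bounded densities, we prove that the system is well posed and converges, for all times and at every positive temperature, to the bipolar drift-diffusion system with Langevin's recombination term. The proof passes through a lattice system with Scharfetter--Gummel jump rates. Its dissipation is bounded below by a term that does not depend on the potential plus a term that is linear in it, and this gives correlation bounds that are uniform in the mesh size. When the binding energy on the lattice stays finite, the same argument yields Debye's recombination rate.
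\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the many-particle limit of the system of Brownian charges
\begin{equation}\label{eq:BC}\tag{{\bf BC}}
 \mathrm{d}X_i=-\frac{\nu_i}{N}\sum_{j\in\calA_t\setminus\{i\}}z_iz_j\nabla g(X_i-X_j)\dd t+\sqrt{2\epsilon\nu_i}\dd B_i,\qquad i\in\calA_t,
\end{equation}
in $\R^d$, $d\ge2$. Here $g$ is the fundamental solution of $-\Delta$, $\epsilon>0$ is the temperature, and $B_1,\dots,B_N$ are independent Brownian motions. Particle $i$ has charge $z_i=\pm1$ and, according to its sign, mobility $\nu_i=\nu_\pm>0$. The set $\calA_t$ contains the labels of the \emph{active} particles. When two active particles of opposite sign collide, both are removed from it.

Our main result is that the densities of the active particles converge to the solution of the drift-diffusion-recombination system
\begin{equation}\label{eq:DDR}\tag{{\bf DDR}}
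 \partial_tc_\pm=\nu_\pm\Div\bigl(\epsilon\nabla c_\pm\pm c_\pm\nabla U\bigr)-k\,c_+c_-,\qquad \nabla U=\nabla g*(c_+-c_-),
\end{equation}
with $k=\nu_++\nu_-$. Thus a positive fraction of the particles annihilates, although they have no size and the force between any two of them carries a factor $1/N$.

\medskip
The law $k=\nu_++\nu_-$ was proposed by Langevin \cite{Langevin} in 1903 for ions in gases, and it is a standard recombination model for semiconductors of low mobility. For ions that react at a positive distance, Debye \cite{Debye} obtained
\begin{equation}\label{eq:debye}
 k_\beta=\frac{\nu_++\nu_-}{1-e^{-\beta}},
\end{equation}
where $\beta$ is the binding energy at contact divided by the temperature. Both formulas come from a computation for one isolated pair. For particles that exert no forces on each other, the passage from such a computation to the many-particle limit was justified in \cite{LangNguyen,Sznitman,HR}.

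Mean-field limits with Coulomb forces are known for repulsive systems \cite{Serfaty,LiLiu,WangZhao} and for attractive systems in the plane \cite{FJ,BJW}; see \cite{BDJ,NguyenSerfaty} for general classes of singular forces. In these works the limit equation conserves mass. For charges of both signs, regularized forces are treated in \cite{GMPS,CGH}, and annihilation is treated in \cite{MPP} on the line and without noise. The closest work is that of van Meurs, Peletier and Slangen \cite{MPS}. They consider the unregularized system in $d=2$ \emph{without} annihilation and prove, for sufficiently weak coupling and along subsequences, convergence to \eqref{eq:DDR} with $k=0$. They leave open whether a mean-field limit exists if colliding particles annihilate. They also point out that the continuum theory of \cite{AMS} does not say how much mass is annihilated. We answer both questions at positive temperature, in every dimension $d\ge2$ and without a restriction on the coupling. We know of no earlier derivation of the laws of Langevin and Debye from a many-particle system with Coulomb forces.

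\medskip
To construct and analyze \eqref{eq:BC}, we place the particles on the lattice $h\mathbb{Z}^d$ and let them interact through the lattice Green function. A jump of particle $i$ to a neighboring site that changes the energy by $\epsilon q$ occurs at the rate
\begin{equation}\label{eq:LC}\tag{{\bf LC$_h$}}
 \frac{\epsilon\nu_i}{h^2}\,\Bern(q),\qquad \Bern(q)\coloneqq\frac{q}{e^q-1},
\end{equation}
and opposite charges annihilate when they meet. Between annihilations, the forward equation of this process is the Scharfetter--Gummel scheme \cite{SG} on the configuration space. The flux between two neighboring configurations with densities $a$ and $b$ is proportional to
\[
 J(a,b,q)\coloneqq\Bern(q)\,a-\Bern(-q)\,b .
\]
For $d\ge3$, the increment $q$ near a collision is unbounded as $h\to0$. We therefore need estimates that hold from the diffusive regime up to the upwind regime.

\subsubsection*{Strategy and outline}
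Figure~\ref{fig:diagram} shows the limits that we prove.

\begin{figure}[ht]
\centering
\begin{tikzcd}[column sep=8em,row sep=3.2em]
\begin{array}{c}\textbf{Lattice charges}\\ \eqref{eq:LC}\end{array}
\arrow[r,"\text{Theorem~\ref{th:lattice}}","N\to\infty"']
\arrow[d,"\text{Theorem~\ref{th:wellposed}}","h\to0"']
&
\begin{array}{c}\textbf{Debye recombination}\\ \eqref{eq:DDR},\ k=k_\beta\end{array}
\arrow[d,dashed,"\beta=\infty"]\\
\begin{array}{c}\textbf{Brownian charges}\\ \eqref{eq:BC}\end{array}
\arrow[r,"\text{Theorem~\ref{th:brownian}}","N\to\infty"']
&
\begin{array}{c}\textbf{Langevin recombination}\\ \eqref{eq:DDR},\ k=\nu_++\nu_-\end{array}
\end{tikzcd}
\caption{In the upper arrow the mesh size depends on $N$ and determines $\beta\in(0,\infty]$. It may tend to zero arbitrarily fast.}\label{fig:diagram}
\end{figure}

Our starting point is an idea of Hraivoronska, Schlichting and Tse \cite{HST}. They regard the potential as a \emph{tilt} and give the Scharfetter--Gummel scheme a dissipation structure that is independent of the tilt and survives the upwind limit. Their Fisher information then splits exactly into a term without the potential, a term linear in the potential, and a non-negative remainder \cite[Section~4.2]{HST}. We cannot use the free energy itself, since a collision of point charges releases an infinite amount of it. Instead, we use the corresponding splitting for $L^p$ norms:
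\begin{equation}\label{eq:splitting}
 -p\,(b^{p-1}-a^{p-1})\,J(a,b,q)\ \ge\ 2\,(b^{p/2}-a^{p/2})^2+(p-1)\,q\,(b^p-a^p).
\end{equation}
Summation by parts turns the last term into the discrete Laplacian of the energy, which is supported where two particles share a site. There, equal charges contribute with the good sign. Opposite charges do not contribute, because they have annihilated. Hence the singular forces within any group of particles never increase the $L^p$ norm of its density.

The forces from outside the group couple these norms into a hierarchy of the type introduced by Bresch, Jabin and Soler \cite{BJS}, which by itself closes only for short times. To reach arbitrary times, we stop the process when the sum of the absolute values of the forces, truncated at a distance $\eta$, reaches a level $M$. Restricting the dynamics to a good event is a common device; see, e.g., \cite{LP}. What matters here is that $M$ can be chosen independently of $\eta$, while the remaining coupling in the hierarchy vanishes as $\eta\to0$.

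Finally, we count annihilations with a two-particle corrector, following the method of Hammond and Rezakhanlou \cite{HR}. Our corrector is built from Onsager's capture probability \cite{Onsager}. His formula remains exact on the lattice for the rates \eqref{eq:LC}, which explains why \eqref{eq:debye} appears without a lattice correction.

Section~\ref{sec:results} contains the assumptions and the main results. We prove \eqref{eq:splitting} and the correlation bounds in Section~\ref{sec:bounds}, and the mean-field limit of the lattice system in Section~\ref{sec:limit}. Section~\ref{sec:brownian} treats the Brownian system. The well-posedness of \eqref{eq:DDR} is recalled in Appendix~\ref{app:pde}.

\section{Assumptions and Main Results}\label{sec:results}

We define the particle systems in Section~\ref{sec:systems}, list the assumptions in Section~\ref{sec:assumptions}, and state the theorems in Section~\ref{sec:main}. The parameters $d\ge2$, $\epsilon>0$ and $\nu_\pm>0$ are fixed, and we set
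\[
 p\coloneqq2d,\qquad p'\coloneqq\frac{2d}{2d-1}.
\]

\subsection{The particle systems}\label{sec:systems}
Let $\calT=h\mathbb{Z}^d$ with $h\in(0,1]$. Integrals and $L^r$ norms on $\calT$ give mass $h^d$ to each site. The letter $e$ denotes one of the $2d$ lattice vectors of length $h$, and
\[
 \dnabla_ef(x)\coloneqq f(x+e)-f(x),\qquad \Delta_hf\coloneqq h^{-2}\sum_e\dnabla_ef,\qquad \kappa(x)\coloneqq(|x|+h)^{1-d}.
\]
By the asymptotics of the Green function and of the potential kernel of the simple random walk \cite[Theorems~4.3.1 and~4.4.4]{LL}, there is an even function $G=G_h$ on $\calT$, maximal at $0$, with
\begin{equation}\label{eq:green}
 -\Delta_hG=h^{-d}\Ind_{\{0\}},\qquad |G(x)-g(x)|\le Ch^2|x|^{-d}\quad\text{for }x\ne0 .
\end{equation}
Uniformly in $h$, the function $G$ is comparable to $(|x|+h)^{2-d}$ if $d\ge3$, and equals $-\frac1{2\pi}\log(|x|+h)+O(1)$ if $d=2$. It follows that
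\begin{equation}\label{eq:green-gradient}
 |\dnabla_eG|\le Ch\kappa,\qquad |\dnabla_eG(x)-e\cdot\nabla g(x)|\le Ch^2|x|^{-d}\quad\text{for }|x|\ge2h .
\end{equation}

For $x\in\calT^N$, let $x^{i,e}$ be obtained by replacing $x_i$ with $x_i+e$, and write $\dnabla_{i,e}F(x)=F(x^{i,e})-F(x)$. For $I\subset\{1,\dots,N\}$ define
\[
 H_I(x)\coloneqq\frac1{2N}\sum_{i,j\in I,\ i\ne j}z_iz_jG(x_i-x_j),\qquad q^I_{i,e}\coloneqq\frac1\epsilon\dnabla_{i,e}H_I .
\]

\begin{definition}[Lattice charges]
The system \eqref{eq:LC} is the Markov chain $(X(t),\calA_t)$ in which particle $i$ jumps by $e$ at rate $\epsilon\nu_ih^{-2}\Bern(q^{\calA}_{i,e})$. If an active particle lands on a site that holds active particles of the opposite sign, then it is removed from $\calA$ together with the one of smallest label. Opposite charges that share a site initially are removed in pairs at time $0$. The time at which $i$ is removed is its \emph{lifetime} $\tau_i\in[0,\infty]$.
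\end{definition}

The rates are bounded for fixed $N$ and $h$. Removed particles continue as free random walks and do not affect the others. We keep this convention in the continuum.

\begin{definition}[Brownian charges]\label{def:BC}
A solution of \eqref{eq:BC} consists of continuous paths $X_i$ and lifetimes $\tau_i\in(0,\infty]$, with $\calA_t=\{i:t<\tau_i\}$, such that
\begin{enumerate}[label=(\roman*)]
\item for all $t\ge0$, with absolutely convergent integrals,
\[
 X_i(t)=X_i(0)-\frac{\nu_i}N\sum_{j\ne i}z_iz_j\int_0^{t\wedge\tau_i\wedge\tau_j}\nabla g(X_i-X_j)\dd s+\sqrt{2\epsilon\nu_i}\,B_i(t);
\]
\item if $i\ne j$, then $X_i(t)\ne X_j(t)$ for $t<\tau_i\wedge\tau_j$; if $z_i=z_j$, this also holds for $t=\tau_i\wedge\tau_j<\infty$;
\item the particles with finite lifetime are matched in pairs $\{i,j\}$ with $z_i=-z_j$, $\tau_i=\tau_j$ and $X_i(\tau_i)=X_j(\tau_j)$.
\end{enumerate}
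\end{definition}

For both systems we define the empirical measures and the recombination count
\[
 \mu_\pm(t)\coloneqq\frac1N\sum_{i\in\calA_t,\ z_i=\pm1}\delta_{X_i(t)},\qquad
 R_t(\varphi)\coloneqq\frac1N\sum_{z_i=1,\ 0<\tau_i\le t}\varphi(X_i(\tau_i)),
\]
and we write $\mu=\mu_++\mu_-$. The dependence on $N$ and $h$ is suppressed.

\subsection{Assumptions on the data and the mesh}\label{sec:assumptions}
We work under the following conditions.

\medskip
\noindent\framebox{\begin{minipage}{0.96\linewidth}
\textbf{Initial data.} The functions $c^0_\pm\in L^1\cap L^\infty(\R^d)$ are non-negative, with masses $m_\pm>0$ and $m_++m_-=1$. The signs are deterministic, and
\begin{equation}\label{ass:data}\tag{A$_0$}
 \frac{\#\{i:z_i=\pm1\}}N\to m_\pm,\qquad X_i(0)\text{ has density }\frac{c^0_\pm}{m_\pm}\text{ if }z_i=\pm1 .
\end{equation}
The initial positions are independent of each other and of the noise. For \eqref{eq:LC} they are rounded to the nearest site.
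\end{minipage}}

\medskip
\noindent\framebox{\begin{minipage}{0.96\linewidth}
\textbf{Mesh size.} The mesh size $h=h_N$ satisfies
\begin{equation}\label{ass:mesh}\tag{A$_h$}
 \lim_{N\to\infty}\frac{G_h(0)}{\epsilon N}=\beta\in(0,\infty].
\end{equation}
\end{minipage}}
\medskip

Under \eqref{ass:mesh} we have $h^{d-2}\le C/N$ if $d\ge3$, and $h$ is exponentially small if $d=2$. The expected fraction of particles removed at time $0$ is thus $O(Nh^d)=o(1)$. By the law of large numbers, $\mu_\pm(0)\to c^0_\pm$ narrowly in probability.

\subsection{Main results}\label{sec:main}
By a solution of \eqref{eq:DDR} on $(0,T)$ we mean a pair $c_\pm\in L^\infty(0,T;L^1\cap L^p)$ such that, for all $\varphi\in C_c^\infty(\R^d)$ and almost every $t$,
\begin{equation}\label{eq:weak}
 \langle\varphi,c_\pm(t)-c^0_\pm\rangle=\int_0^t\!\!\int\nu_\pm\bigl(\epsilon\Delta\varphi\mp\nabla\varphi\cdot\nabla U\bigr)c_\pm-k\,\varphi\,c_+c_-\dd x\dd s .
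\end{equation}
For $k\ge\nu_++\nu_-$ there is exactly one solution, and it is global and bounded (Proposition~\ref{prop:pde}). We write $\|\cdot\|_{\rm BL}$ for the norm dual to the bounded Lipschitz functions.

The first theorem concerns the lattice system.

\begin{mainthm}\label{th:lattice}
Assume \eqref{ass:data} and \eqref{ass:mesh}, and let $c_\pm$ solve \eqref{eq:DDR} with $k=k_\beta$ given by \eqref{eq:debye}. Then, for every $T>0$, the system \eqref{eq:LC} satisfies, in probability as $N\to\infty$,
\begin{enumerate}[label=(\arabic*)]
\item $\sup_{t\le T}\|\mu_\pm(t)-c_\pm(t)\|_{\rm BL}\to0$;
\item $R_T(\varphi)\to k_\beta\int_0^T\!\int\varphi\,c_+c_-\dd x\dd t$ for every $\varphi\in C_b^3(\R^d)$.
\end{enumerate}
\end{mainthm}

Next, we fix $N$ and remove the lattice. In particular, collisions of equal charges, and hence all collisions of three or more particles, have probability zero.

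\begin{mainthm}\label{th:wellposed}
Fix $N$, and let the initial positions be as in \eqref{ass:data}. Then
\begin{enumerate}[label=(\arabic*)]
\item almost surely, \eqref{eq:BC} has exactly one solution, which is a non-anticipating function of the initial positions and the Brownian motions;
\item as $h\to0$, the paths and lifetimes of \eqref{eq:LC} converge in law to this solution.
\end{enumerate}
\end{mainthm}

Together, these results give Langevin's law for point charges.

\begin{mainthm}\label{th:brownian}
Assume \eqref{ass:data}, and let $c_\pm$ solve \eqref{eq:DDR} with $k=\nu_++\nu_-$. Then, for every $T>0$, the system \eqref{eq:BC} satisfies
\[
 \sup_{t\le T}\|\mu_\pm(t)-c_\pm(t)\|_{\rm BL}\to0\qquad\text{in probability as }N\to\infty .
\]
\end{mainthm}

\begin{remark}
In the normalization of \cite{MPS}, where $d=2$ and the pair force is $\pm\overline\gamma N^{-1}x/|x|^2$, the rate in Theorem~\ref{th:brownian} is $k=4\pi\overline\gamma$. It does not depend on the temperature. Our estimates do, and we make no claim about a joint limit with $\epsilon\to0$.
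\end{remark}

\section{Tilt-Independent Dissipation and Correlation Bounds}\label{sec:bounds}

We collect the properties of the flux in Section~\ref{sec:cell} and apply them to groups of particles in Section~\ref{sec:hierarchy}. In this section, $C$ and $C_0$ depend only on $d$, $\epsilon$ and $\nu_\pm$.

\subsection{The cell problem}\label{sec:cell}
For $V:\calT\to\R$ let
\[
 L_Vf\coloneqq h^{-2}\sum_e\Bern(\dnabla_eV)\,\dnabla_ef .
\]
The next lemma uses the representation of the flux by a one-dimensional boundary value problem, as in \cite{EFG,HST}. For related inequalities with general convex entropies, see \cite{CH}.

\begin{lemma}\label{lem:cell}
The following statements hold.
\begin{enumerate}[label=(\alph*)]
\item Inequality \eqref{eq:splitting} is valid for all $a,b\ge0$ and $q\in\R$.
\item $L_V\exp(V)=\exp(V)\,\Delta_hV$ for every $V:\calT\to\R$.
\item The function $\Bern$ is positive and $1$-Lipschitz, and $\Bern(q)=1-q/2+O(q^2)$.
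\end{enumerate}
\end{lemma}
\begin{proof}
\emph{(a)} Let $u$ solve $u'+qu=-J(a,b,q)$ on $[0,1]$ with $u(0)=a$. Since $1/\Bern(q)=\int_0^1\exp(qs)\dd s$ and $\Bern(-q)=\exp(q)\Bern(q)$, we have $u(1)=b$. The function $u$ is monotone, hence non-negative. Therefore
\begin{align*}
 -p(b^{p-1}-a^{p-1})J&=p(p-1)\int_0^1u^{p-2}u'(u'+qu)\dd s\\
 &=\frac{4(p-1)}p\int_0^1|(u^{p/2})'|^2\dd s+(p-1)q(b^p-a^p),
\end{align*}
and Jensen's inequality gives the claim.

\emph{(b)} Apply $\Bern(q)(\exp(q)-1)=q$ with $q=\dnabla_eV$ and sum over $e$.

\emph{(c)} The formula for $1/\Bern$ shows that $\Bern$ is positive and decreasing, and it gives the expansion. As $\Bern(q)+q=\Bern(-q)$ is increasing, $-1\le\Bern'\le0$.
\end{proof}

\subsection{The stopped hierarchy}\label{sec:hierarchy}
For $\eta\in[h,1]$ we introduce a long-range and a short-range kernel,
\[
 \ell_\eta(x)\coloneqq\max\{|x|,\eta\}^{1-d},\qquad s_\eta(x)\coloneqq\kappa(x)\Ind_{\{|x|\le2\eta\}} .
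\]
They satisfy
\begin{equation}\label{eq:kernels}
 \kappa\le\ell_\eta+s_\eta,\qquad \|s_\eta\|_{p'}\le C\eta^{1-d/p}=C\eta^{1/2}.
\end{equation}
Given $M\ge1$, define the stopping times
\[
 \sigma\coloneqq\inf\bigl\{t\ge0:\|\ell_\eta*\mu(t)\|_{L^\infty(\R^d)}\ge M\bigr\},\qquad \sigma_I\coloneqq\sigma\wedge\min_{i\in I}\tau_i .
\]
Since $\ell_\eta\ge0$, the bound by $M$ before time $\sigma$ holds for every subfamily of the active particles. By \eqref{eq:green-gradient} and Lemma~\ref{lem:cell}(c), we obtain for $i\in I$ and $t<\sigma_I$
\begin{equation}\label{eq:outside}
 \bigl|\Bern(q^\calA_{i,e})-\Bern(q^I_{i,e})\bigr|\le Ch\,(M+S^I_i),\qquad S^I_i\coloneqq\frac1N\sum_{j\in\calA_t\setminus I}s_\eta(X_i-X_j).
\end{equation}

We only need the relative positions within a group. For $I\neq\emptyset$, let $\calT_I$ be the quotient of $\calT^I$ by simultaneous translations, with mass $h^{d(|I|-1)}$ at each point. Let $[X_I]\in\calT_I$ be the class of $(X_i)_{i\in I}$, and set
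\[
 \rho_I(t,x)\coloneqq h^{-d(|I|-1)}\,\Prob\bigl(t<\sigma_I,\ [X_I(t)]=x\bigr),\qquad Z_I(t)\coloneqq\|\rho_I(t)\|_p^p .
\]
The functions $q^I_{i,e}$ are well defined on $\calT_I$. Note also that
\begin{equation}\label{eq:vanish}
 \rho_I(t,x)=0\qquad\text{if }x_i=x_j\text{ for some }i,j\in I\text{ with }z_i=-z_j .
\end{equation}

\begin{lemma}\label{lem:hierarchy}
For $|I|\ge2$, with the maximum over the empty set equal to zero,
\[
 Z_I'\le C_0|I|\Bigl(M^2Z_I+\eta^d\max_{j\notin I}Z_{I\cup\{j\}}\Bigr).
\]
\end{lemma}
\begin{proof}
The rates are bounded, so $\rho_I$ is continuously differentiable in time with values in $L^1(\calT_I)$, and all sums below converge absolutely. Let
\[
 \vartheta_{i,e}(x)\coloneqq h^{-d(|I|-1)}\,\E\bigl[\Bern(q^\calA_{i,e});\ t<\sigma_I,\ [X_I(t)]=x\bigr].
\]
Every jump of a particle in $I$ leaves the event $\{t<\sigma_I,\,[X_I(t)]=x\}$, and only such a jump can enter it. Annihilation and stopping cause additional losses, which we discard. Hence
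\begin{equation}\label{eq:forward}
 \partial_t\rho_I(x)\le\sum_{i\in I}\frac{\epsilon\nu_i}{h^2}\sum_e\bigl(\vartheta_{i,-e}(x^{i,e})-\vartheta_{i,e}(x)\bigr).
\end{equation}
By \eqref{eq:outside}, $\vartheta_{i,e}=\Bern(q^I_{i,e})\rho_I+hr_{i,e}$ with
\[
 |r_{i,e}(x)|\le CM\rho_I(x)+\frac CN\sum_{j\notin I}\int_\calT s_\eta(y)\,\rho_{I\cup\{j\}}(x,y)\dd y ,
\]
where $y=x_j-x_i$. H\"older's inequality and \eqref{eq:kernels} give
\begin{equation}\label{eq:remainder}
 \|r_{i,e}\|_p\le CMZ_I^{1/p}+C\eta^{1/2}\max_{j\notin I}Z_{I\cup\{j\}}^{1/p}.
\end{equation}

We multiply \eqref{eq:forward} by $p\rho_I^{p-1}$, integrate, and symmetrize. With the abbreviations $a=\rho_I(x)$, $b=\rho_I(x^{i,e})$, $q=q^I_{i,e}(x)=-q^I_{i,-e}(x^{i,e})$ and $r=r_{i,e}(x)-r_{i,-e}(x^{i,e})$, this yields
\[
 Z_I'\le\sum_{i\in I}\frac{\epsilon\nu_i}{2h^2}\sum_e\int_{\calT_I}p\,(b^{p-1}-a^{p-1})\bigl(J(a,b,q)+hr\bigr)\dd x .
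\]
Now apply \eqref{eq:splitting}. For the term that is linear in $q$, summation by parts, \eqref{eq:green} and \eqref{eq:vanish} show that
\[
 -\frac12\sum_e\int q\,(b^p-a^p)\dd x=\int\rho_I^p\sum_eq^I_{i,e}\dd x
 =-\frac{h^{2-d}}{\epsilon N}\sum_{j\in I\setminus\{i\}}z_iz_j\int_{\{x_i=x_j\}}\rho_I^p\dd x\le0 .
\]
For the term with $r$, we use $|b^{p-1}-a^{p-1}|\le2|b^{p/2}-a^{p/2}|\max\{a,b\}^{p/2-1}$ to get
\[
 p\,|b^{p-1}-a^{p-1}|\,h|r|\le2(b^{p/2}-a^{p/2})^2+\tfrac12p^2h^2\max\{a,b\}^{p-2}r^2 .
\]
The first summand is absorbed by the tilt-independent term in \eqref{eq:splitting}. By H\"older's inequality, what remains is
\[
 Z_I'\le CZ_I^{1-2/p}\sum_{i\in I}\sum_e\|r_{i,e}\|_p^2 .
\]
We conclude by \eqref{eq:remainder} and Young's inequality, using $M\ge1$ and $p/2=d$.
\end{proof}

\begin{proposition}[Correlation bounds]\label{prop:tree}
Let the initial positions be as in \eqref{ass:data}, and let $T>0$.
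\begin{enumerate}[label=(\roman*)]
\item For every $M\ge1$ there are $\eta\in(0,1]$ and $\theta<\infty$, independent of $N$ and of $h\le\eta$, with the following property. For every $t\le T$, every tree with vertex set $I$, and all functions $f_{ij}\ge0$ attached to its edges,
\begin{equation}\label{eq:tree}
 \E\Bigl[\prod_{ij}f_{ij}\bigl(X_i(t)-X_j(t)\bigr);\ t<\sigma_I\Bigr]\le\prod_{ij}\bigl(\theta\|f_{ij}\|_{p'}\bigr).
\end{equation}
\item For $M=2$ and $\eta=1$ we have $\sigma=\infty$, and \eqref{eq:tree} holds with a constant $\theta$ that depends on $N$ but not on $h$.
\end{enumerate}
\end{proposition}
\begin{proof}
The differences along the edges of a tree are coordinates on $\calT_I$. By H\"older's inequality, it suffices to show $\|\rho_I(t)\|_p\le\theta^{|I|-1}$. This is trivial for $|I|=1$. Conditioning on one particle shows that it holds at $t=0$ with $\theta_0\coloneqq\max_\pm\|c^0_\pm/m_\pm\|_p$, since rounding does not increase $L^p$ norms.

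For (i), set $y(t)\coloneqq\theta_0^p\exp(2C_0(M^2+1)t)$, and then choose $\eta$ with $\eta^dy(T)\le1$. For $n\ge2$ and $t\le T$,
\[
 (y^{n-1})'=2(n-1)C_0(M^2+1)y^{n-1}\ge C_0n\bigl(M^2y^{n-1}+\eta^dy^n\bigr).
\]
Lemma~\ref{lem:hierarchy} and downward induction from $|I|=N$ give $Z_I\le y^{|I|-1}$. We take $\theta=y(T)^{1/p}$.

For (ii), note that $\ell_1*\mu\le1$, and apply Gr\"onwall's lemma successively for $|I|=N,\dots,2$.
\end{proof}

\section{Mean-Field Limit of the Lattice System}\label{sec:limit}

The proof of Theorem~\ref{th:lattice} has three parts. We identify the transport terms in Section~\ref{sec:transport} and the recombination term in Section~\ref{sec:recombination}, both up to time $\sigma$. In Section~\ref{sec:conclusion} we pass to the limit and show that $\Prob(\sigma\le T)\to0$.

Fix $T>0$, write $k=k_\beta$, and set
\begin{equation}\label{eq:M}
 M\coloneqq1+\sup_{t\ge0}\bigl\||\cdot|^{1-d}*(c_++c_-)(t)\bigr\|_\infty ,
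\end{equation}
which is finite by Proposition~\ref{prop:pde}. We fix $\eta$ and $\theta$ according to Proposition~\ref{prop:tree}(i). A second length $\delta\in(0,1]$ will tend to zero after $N\to\infty$, and $N$ is always large depending on $\delta$. Constants $C$ may now depend on the fixed quantities and on the test function $\varphi\in C_b^3(\R^d)$. They do not depend on $N$, and dependence on $\delta$ is shown by a subscript.

For bounded functions $F,F'$ of the positions, let
\[
 \calL F\coloneqq\sum_{i,e}\frac{\epsilon\nu_i}{h^2}\Bern(q^\calA_{i,e})\dnabla_{i,e}F,\qquad
 \Gamma(F,F')\coloneqq\sum_{i,e}\frac{\epsilon\nu_i}{h^2}\Bern(q^\calA_{i,e})\dnabla_{i,e}F\,\dnabla_{i,e}F' .
\]
By Dynkin's formula, $F(X(t))-F(X(0))-\int_0^t\calL F\dd s$ is a martingale. The predictable covariation of two such martingales is $\int_0^t\Gamma(F,F')\dd s$, and
\begin{equation}\label{eq:product}
 \calL(FF')=F\calL F'+F'\calL F+\Gamma(F,F').
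\end{equation}

\subsection{The transport terms}\label{sec:transport}
Fix a radial function $\zeta\in C_c^\infty(\{|x|<1\};[0,1])$ with $\zeta=1$ on $\{|x|\le1/2\}$. Let $\zeta_\delta\coloneqq\zeta(\cdot/\delta)$, $K_\delta\coloneqq(1-\zeta_\delta)\nabla g$, and
\[
 \calD^\delta_\pm(\mu_+,\mu_-)\coloneqq\nu_\pm\int\bigl(\epsilon\Delta\varphi\mp\nabla\varphi\cdot K_\delta*(\mu_+-\mu_-)\bigr)\dd\mu_\pm .
\]

\begin{lemma}\label{lem:transport}
We have
\begin{equation}\label{eq:transport}
 \limsup_{N\to\infty}\E\sup_{t\le T\wedge\sigma}\Bigl|\langle\varphi,\mu_\pm(t)-\mu_\pm(0)\rangle+R_t(\varphi)-\int_0^t\calD^\delta_\pm(\mu_+,\mu_-)\dd s\Bigr|\le C\delta^{1/2}
\end{equation}
and
\begin{equation}\label{eq:tails}
 \lim_{r\to\infty}\limsup_{N\to\infty}\E\sup_{t\le T\wedge\sigma}\mu(t)(\{|x|\ge r\})=0 .
\end{equation}
\end{lemma}
\begin{proof}
We apply Dynkin's formula to the right-hand side of
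\[
 \langle\varphi,\mu_\pm(t)-\mu_\pm(0)\rangle+R_t(\varphi)=\frac1N\sum_{z_i=\pm1}\bigl(\varphi(X_i(t\wedge\tau_i))-\varphi(X_i(0))\bigr).
\]
The martingales of different particles are orthogonal. By \eqref{eq:outside} with $I=\{i\}$ and \eqref{eq:tree}, each has variance at most $C$ at time $T\wedge\sigma$. By Doob's inequality, their total contribution is $O(N^{-1/2})$.

For an active particle $i$, let $E_i\coloneqq K_\delta*(\mu_+-\mu_-)(X_i)$ and $W_i\coloneqq N^{-1}\sum_{j\in\calA_t\setminus\{i\}}s_\delta(X_i-X_j)$. By \eqref{eq:green-gradient}, $\epsilon q^\calA_{i,e}=z_i\,e\cdot E_i+O(hW_i)+O_\delta(h^2)$. Lemma~\ref{lem:cell}(c) then gives
\begin{equation}\label{eq:rate-expansion}
 \Bern(q^\calA_{i,e})=1-\frac{z_i}{2\epsilon}\,e\cdot E_i+O(hW_i)+O_\delta(h^2),
\end{equation}
and hence
\[
 \calL[\varphi(X_i)]=\nu_i\bigl(\epsilon\Delta\varphi(X_i)-z_i\nabla\varphi(X_i)\cdot E_i\bigr)+O(W_i)+O_\delta(h).
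\]
Since $\E[W_i;\,t<\sigma_{\{i\}}]\le C\delta^{1/2}$ by \eqref{eq:kernels} and \eqref{eq:tree}, this proves \eqref{eq:transport}.

For \eqref{eq:tails}, take $\varphi=1-\zeta(\cdot/r)$ with $r\ge1$. Then $R_t(\varphi)\ge0$, and \eqref{eq:outside} gives $|\calL[\varphi(X_i)]|\le Cr^{-1}(M+S^{\{i\}}_i)$ with $C$ independent of $r$. The upper limit in $N$ is therefore at most $\langle\varphi,c^0_++c^0_-\rangle+C/r$.
\end{proof}

\subsection{The recombination term}\label{sec:recombination}
Let $V\coloneqq-G/(\epsilon N)$. The relative position of an isolated pair of opposite charges has the generator $\epsilon(\nu_++\nu_-)L_V$. Denote by $g_\delta$ the value of $g$ on the sphere of radius $2\delta$, and define
\[
 v\coloneqq1-\exp\Bigl(-\frac{G-g_\delta}{\epsilon N}\Bigr),\qquad w\coloneqq\frac{\zeta_\delta v}{v(0)},\qquad
 \chi_\delta\coloneqq(g-g_\delta)\Delta\zeta_\delta+2\nabla\zeta_\delta\cdot\nabla g .
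\]
The function $\chi_\delta=\delta^{-d}\chi_1(\cdot/\delta)$ is smooth and supported in $\{|x|\le\delta\}$, so $|\chi_\delta|\le C\delta^{-1}s_\delta$. Moreover, $\int_{\R^d}\chi_\delta\dd x=1$, because the distributional Laplacian of $\zeta_\delta(g-g_\delta)$ is $\chi_\delta$ minus the Dirac mass at $0$.

\begin{lemma}[Corrector]\label{lem:corrector}
The function $w$ is even, and
\begin{equation}\label{eq:w-bounds}
 0\le w\le w(0)=1,\qquad Nw\le C\delta s_\delta,\qquad N|\dnabla_ew|\le Chs_\delta .
\end{equation}
Furthermore, $\epsilon(\nu_++\nu_-)NL_Vw-k\chi_\delta\to0$ uniformly on $\calT\setminus\{0\}$ as $N\to\infty$.
\end{lemma}
\begin{proof}
By \eqref{ass:mesh}, $v(0)\to1-\exp(-\beta)>0$. On $\{|x|\le3\delta/2\}$ we have $0\le G-g_\delta\le C\delta\kappa$ for small $h$. The upper bound follows from the size of $G$. The lower bound holds near the boundary of this ball by \eqref{eq:green}, and inside because $G$ is superharmonic. Together with $G\le G(0)$ and \eqref{eq:green-gradient}, this gives \eqref{eq:w-bounds}.

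By Lemma~\ref{lem:cell}(b) and \eqref{eq:green}, $L_Vv=0$ on $\calT\setminus\{0\}$. On this set, therefore,
\[
 L_V(\zeta_\delta v)=vL_V\zeta_\delta+h^{-2}\sum_e\Bern(\dnabla_eV)\,\dnabla_e\zeta_\delta\,\dnabla_ev .
\]
The right-hand side vanishes outside $\{\delta/4\le|x|\le2\delta\}$. On this annulus we have, uniformly,
\[
 \epsilon Nv=g-g_\delta+o(1),\qquad \epsilon N\dnabla_ev=e\cdot\nabla g+o(h),\qquad \Bern(\dnabla_eV)=1+o(h).
\]
Thus $\epsilon NL_V(\zeta_\delta v)=\chi_\delta+o(1)$, and it remains to divide by $v(0)$.
\end{proof}

For particles $i,j$ of opposite sign we write
\[
 w_{ij}\coloneqq w(X_i-X_j),\qquad s_{ij}\coloneqq s_\delta(X_i-X_j),\qquad F_{ij}\coloneqq\varphi(X_i)\,w_{ij}.
\]
The choice $\varphi\equiv1$ is allowed and gives $F_{ij}=w_{ij}$. We omit the braces around index sets.

\begin{lemma}\label{lem:pairs}
Let $j\ne l$ both have the sign opposite to that of $i$.
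\begin{enumerate}[label=(\roman*)]
\item For $t<\sigma_{ij}$,
\[
 \bigl|N\calL F_{ij}-k\varphi(X_i)\chi_\delta(X_i-X_j)\bigr|\le Cs_{ij}\bigl(1+S^{ij}_i+S^{ij}_j\bigr).
\]
\item For $F\in\{F_{ij},F_{ji}\}$ and $F'\in\{F_{il},F_{li}\}$,
\[
 \E\int_0^{T\wedge\sigma_{ijl}}|\Gamma(F,F')|\dd t\le C\delta N^{-2}.
\]
\item $\E\bigl[(w_{ij}w_{il})(T\wedge\sigma_{ijl});\ \sigma_{ijl}>0\bigr]\le C\delta^{1/2}N^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y=X_i-X_j$, which is non-zero before $\sigma_{ij}$. By \eqref{eq:w-bounds},
\begin{equation}\label{eq:increments}
 |\dnabla_{i,e}F_{ij}|+|\dnabla_{j,e}F_{ij}|\le C\min\bigl\{\Ind_{\{|y|\le2\delta\}},\ hs_{ij}/N\bigr\}.
\end{equation}

\emph{(i)} By \eqref{eq:outside} and \eqref{eq:increments}, replacing $q^\calA$ with $q^{ij}$ in $\calL F_{ij}$ causes an error of the allowed size. The result of this replacement is
\[
 \epsilon(\nu_++\nu_-)\,\varphi(X_i)\,L_Vw(y)+\frac{\epsilon\nu_i}{h^2}\sum_e\Bern(\dnabla_eV(y))\,\dnabla_e\varphi(X_i)\,w(y+e).
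\]
Lemma~\ref{lem:corrector} applies to the first term. Its error vanishes for $|y|>2\delta$, and $s_{ij}\ge3^{1-d}$ otherwise. In the second term we write $\Bern(\dnabla_eV)=1+O(h\kappa/N)$. Since $w\le1$, the $O$-part contributes at most $Cs_{ij}/N$. The rest is $\epsilon\nu_i$ times
\[
 w(y)\Delta_h\varphi(X_i)+h^{-2}\sum_e\dnabla_e\varphi(X_i)\dnabla_ew(y),
\]
which is also $O(s_{ij}/N)$.

\emph{(ii)} Only the jumps of $i$ contribute to $\Gamma(F,F')$. By \eqref{eq:outside},
\[
 \Bern(q^\calA_{i,e})\le C\bigl(1+S^{ijl}_i\bigr)+\frac{Ch}N\kappa(X_i-X_j)+\frac{Ch}N\kappa(X_i-X_l).
\]
With the first summand, we use the second bound in \eqref{eq:increments} for both increments. With the second summand, we use the first bound for $F$ and the second for $F'$. The third summand is symmetric to the second. This gives
\[
 |\Gamma(F,F')|\le CN^{-2}s_{ij}s_{il}\bigl(1+S^{ijl}_i\bigr),
\]
and \eqref{eq:tree} applies.

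\emph{(iii)} We use Dynkin's formula and \eqref{eq:product}. The initial value has expectation at most $C\delta^3N^{-2}$ by \eqref{eq:w-bounds} and \eqref{eq:tree}, and the $\Gamma$-term is covered by (ii). By (i),
\[
 w_{il}|\calL w_{ij}|\le CN^{-1}w_{il}\,s_{ij}\bigl(\delta^{-1}+S^{ij}_i+S^{ij}_j\bigr).
\]
For the summands of $S^{ij}_i$ and $S^{ij}_j$ that belong to particle $l$, we use $w_{il}\le1$. Everywhere else we use $w_{il}\le C\delta s_{il}/N$. Thus
\[
 w_{il}|\calL w_{ij}|\le CN^{-2}s_{ij}\Bigl(s_{il}\bigl(1+S^{ijl}_i+S^{ijl}_j\bigr)+s_\eta(X_i-X_l)+s_\eta(X_j-X_l)\Bigr).
\]
Each product on the right runs over a tree that contains the edge $ij$. By \eqref{eq:tree}, the expectation on $\{t<\sigma_{ijl}\}$ is at most $C\delta^{1/2}N^{-2}$. The same holds for $w_{ij}|\calL w_{il}|$.
\end{proof}

We can now express the number of annihilations through the empirical measures. Let
\[
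 \calQ^\delta(\mu_+,\mu_-)\coloneqq\iint\varphi(x)\chi_\delta(x-y)\,\mu_+(\mathrm{d}x)\,\mu_-(\mathrm{d}y).
\]

\begin{proposition}\label{prop:reaction}
We have
\[
 \limsup_{N\to\infty}\ \sup_{t\le T}\ \E\Bigl[\Bigl|R_t(\varphi)-k\int_0^t\calQ^\delta(\mu_+,\mu_-)\dd s\Bigr|;\ t<\sigma\Bigr]\le C\delta^{1/2}.
\]
\end{proposition}
\begin{proof}
All sums run over the pairs with $z_i=1$, $z_j=-1$ and $\sigma_{ij}>0$. Dynkin's formula gives
\begin{equation}\label{eq:dynkin}
 \frac1N\sum F_{ij}(t\wedge\sigma_{ij})=\frac1N\sum F_{ij}(0)+\frac1N\sum\int_0^{t\wedge\sigma_{ij}}\calL F_{ij}\dd s+\frac1N\sum\mathfrak m_{ij}(t)
\end{equation}
with martingales $\mathfrak m_{ij}$ stopped at $\sigma_{ij}$.

On $\{t<\sigma\}$, three kinds of pairs appear on the left-hand side. The pairs that have annihilated each other contribute exactly $R_t(\varphi)$, since $w(0)=1$. The pairs that are still active contribute at most $C\delta^{3/2}$ in $L^1(\Prob)$, by \eqref{eq:w-bounds} and \eqref{eq:tree}. In each remaining pair, one member has annihilated with a third particle $l$ at time $\sigma_{ij}=\sigma_{ijl}$. At that time $|F_{ij}|\le Cw_{ij}w_{il}$ if this member is $i$, and $|F_{ij}|\le Cw_{ji}w_{jl}$ if it is $j$. Summing Lemma~\ref{lem:pairs}(iii) over all triples, we see that these pairs contribute at most $C\delta^{1/2}$.

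On the right-hand side of \eqref{eq:dynkin}, the first term is at most $C\delta^{3/2}$ in $L^1(\Prob)$. By Lemma~\ref{lem:pairs}(i) and \eqref{eq:tree}, the second term differs from $k\int_0^{t\wedge\sigma}\calQ^\delta\dd s$ by at most $C\delta^{1/2}$.

It remains to bound the martingales. Lemma~\ref{lem:pairs}(i) and \eqref{eq:tree} give
\[
 \E\int_0^{T\wedge\sigma_{ij}}|\calL F_{ij}|\dd s\le C_\delta/N .
\]
With $\varphi\equiv1$, Dynkin's formula then yields $\E[w_{ij}(T\wedge\sigma_{ij});\,\sigma_{ij}>0]\le C_\delta/N$. Using \eqref{eq:product} and $|F_{ij}|\le Cw_{ij}\le C$, we find
\[
 \E\,\mathfrak m_{ij}(T)^2\le\E\bigl[F_{ij}^2(T\wedge\sigma_{ij});\,\sigma_{ij}>0\bigr]+2\,\E\int_0^{T\wedge\sigma_{ij}}|F_{ij}\calL F_{ij}|\dd s\le C_\delta/N .
\]
The martingales of disjoint pairs are orthogonal. For the $O(N^3)$ choices of two pairs with one common particle, Lemma~\ref{lem:pairs}(ii) bounds the covariance by $CN^{-2}$. Hence the last term in \eqref{eq:dynkin} has variance at most $C_\delta/N$.
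\end{proof}

\subsection{Compactness and convergence}\label{sec:conclusion}
We first identify the limit of the stopped process.

\begin{lemma}\label{lem:stopped}
For every $\varphi\in C_c^\infty(\R^d)$,
\[
 \int_0^{T\wedge\sigma}|\langle\varphi,\mu_\pm(t)-c_\pm(t)\rangle|\dd t\to0\qquad\text{in probability.}
\]
\end{lemma}
\begin{proof}
Let $\calM$ be the compact metric space of pairs of non-negative measures with total mass at most one, with the vague topology. We have $|R_T|(\R^d)\le1$. By the proof of Lemma~\ref{lem:transport}, $t\mapsto\langle\varphi,\mu_\pm(t\wedge\sigma)\rangle$ is thus the sum of a process of bounded expected variation and a martingale that tends to zero. Its laws are therefore tight in $L^1(0,T)$. Taking countably many $\varphi$, we see that the laws of $(\mu_\pm(\cdot\wedge\sigma),T\wedge\sigma)$ are tight in $L^1(0,T;\calM)\times[0,T]$. Let $(u_\pm,\varsigma)$ be a limit in law along a subsequence, and set $u=u_++u_-$.

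Let $\psi\in C_c(\R^d)$ be non-negative. We apply \eqref{eq:tree} to a star with $n$ edges and sum over the labels. Terms with repeated labels contribute $O(1/N)$, so by lower semicontinuity
\[
 \E\int_0^\varsigma\!\!\int\langle\psi(\cdot-a),u(t)\rangle^n\,u(t,\mathrm{d}a)\dd t\le T\bigl(\theta\|\psi\|_{L^{p'}(\R^d)}\bigr)^n .
\]
Letting $n\to\infty$, we get $\langle\psi(\cdot-a),u(t)\rangle\le\theta\|\psi\|_{p'}$ almost surely, for almost every $t<\varsigma$ and $u(t)$-almost every $a$. This holds simultaneously for a countable dense family of $\psi$. If $u(t)\ne0$, a single such point $a$ shows that $u(t)$ has a density with $\|u(t)\|_p\le\theta$. Hence $u_\pm\in L^\infty(0,\varsigma;L^1\cap L^p)$ almost surely.

For $\varphi\in C_c^\infty$, the functionals $\calD^\delta_\pm$ and $\calQ^\delta$ are continuous on $\calM$, since their kernels are continuous and vanish at infinity. Lemma~\ref{lem:transport} and Proposition~\ref{prop:reaction} give
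\[
 \E\int_0^\varsigma\Bigl|\langle\varphi,u_\pm(t)-c^0_\pm\rangle-\int_0^t(\calD^\delta_\pm-k\calQ^\delta)(u_+,u_-)\dd s\Bigr|\dd t\le C\delta^{1/2}.
\]
As $\delta\to0$, we have $K_\delta*u_\pm\to\nabla g*u_\pm$ in $L^\infty$ and $\chi_\delta*u_-\to u_-$ in $L^2$, with deterministic bounds. So $u_\pm$ almost surely satisfies \eqref{eq:weak} on $(0,\varsigma)$, first for countably many $\varphi$ and then for all by density. Proposition~\ref{prop:pde} gives $u_\pm=c_\pm$ on $(0,\varsigma)$. Since the subsequence was arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lattice}]
Let $\varphi\in C_c^\infty$ be non-negative, and set $y(t)=\langle\varphi,\mu_\pm(t)-c_\pm(t)\rangle$. The function $R_t(\varphi)$ is non-decreasing in $t$, and $\langle\varphi,c_\pm(t)\rangle$ is Lipschitz. By \eqref{eq:transport},
\begin{equation}\label{eq:one-sided}
 y(t)\le y(s)+C_\delta(t-s)+Y_\delta\qquad\text{for }0\le s\le t\le T\wedge\sigma,
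\end{equation}
with random variables $Y_\delta\ge0$ such that $\limsup_N\E Y_\delta\le C\delta^{1/2}$. Let $r\in(0,1)$. We average over $s\in[t-r,t]$, or take $s=0$ if $t<r$, and find
\[
 \sup_{t\le T\wedge\sigma}y(t)\le|y(0)|+\frac1r\int_0^{T\wedge\sigma}|y|\dd s+C_\delta r+Y_\delta .
\]
Let $N\to\infty$, then $r\to0$, then $\delta\to0$. By Lemma~\ref{lem:stopped}, the positive part of $y$ tends to zero in probability, uniformly on $[0,T\wedge\sigma]$.

By \eqref{eq:tails} and the Arzel\`a--Ascoli theorem, this convergence is uniform over any family of non-negative test functions that is bounded in $W^{1,\infty}(\R^d)$. We apply it to the translates of $\ell_\eta$. Since $\ell_\eta\le|\cdot|^{1-d}$, the definition \eqref{eq:M} gives
\[
 \sup_{t\le T\wedge\sigma}\|\ell_\eta*\mu(t)\|_\infty\le M-\tfrac12
\]
with probability tending to one. On $\{\sigma\le T\}$ the left-hand side is at least $M$. Hence $\Prob(\sigma\le T)\to0$.

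Averaging \eqref{eq:one-sided} over $t\in[s,s+r]$ now shows that the negative part of $y$ also tends to zero, uniformly on $[0,T-1]$. Together with \eqref{eq:tails} and $c_\pm\in C([0,T];L^1)$, this proves (1), since $T$ was arbitrary. Assertion (2) follows from (1) and Proposition~\ref{prop:reaction} by letting $N\to\infty$ and then $\delta\to0$.
\end{proof}

\section{From Lattice Charges to Brownian Charges}\label{sec:brownian}

We now fix $N$ and let $h\to0$. Constants may depend on $N$ and $T$. We use Proposition~\ref{prop:tree}(ii), so that $\sigma=\infty$ and $\sigma_{ij}=\tau_i\wedge\tau_j$. The next lemma says that equal charges do not meet, and that opposite charges do not separate once they have met.

\begin{lemma}\label{lem:collisions}
Let $i\ne j$ and $Y=X_i-X_j$.
\begin{enumerate}[label=(\roman*)]
\item If $z_i=z_j$, then
\[
 \lim_{a\to0}\limsup_{h\to0}\Prob\bigl(|Y(t)|<a\text{ for some }t\le T\wedge\sigma_{ij}\bigr)=0 .
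\]
\item If $z_i=-z_j$ and $r\in(0,1]$, then
\[
 \lim_{a\to0}\limsup_{h\to0}\Prob\bigl(|Y(s)|<a,\ |Y(t)|\ge r\text{ for some }s\le t\le T\wedge\sigma_{ij}\bigr)\le Cr^{1/2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V=z_iz_jG/(\epsilon N)$ and $f_\lambda=\min\{\exp(V)/\lambda,1\}$ for $\lambda>0$. By Lemma~\ref{lem:cell}(b), $L_V\exp(V)\le0$ at every value that $Y$ can take before $\sigma_{ij}$. The same is then true of $L_Vf_\lambda$. By \eqref{eq:outside},
\begin{equation}\label{eq:super}
 \calL[f_\lambda(Y)]\le C\bigl(1+S^{ij}_i+S^{ij}_j\bigr)\,h^{-1}\max_e|\dnabla_ef_\lambda(Y)|\qquad\text{for }t<\sigma_{ij}.
\end{equation}
Moreover, $f_\lambda$ is a $1$-Lipschitz function of $V$, so $|\dnabla_ef_\lambda|\le Ch\kappa$ with $C$ independent of $\lambda$. Below, $h\le r\le1$.

\emph{(i)} On $\{|y|>2r\}$ we have $f_\lambda+h^{-1}|\dnabla_ef_\lambda|\le C_r/\lambda$. We apply Dynkin's formula up to the first time at which $f_\lambda(Y)=1$. With \eqref{eq:super} and \eqref{eq:tree}, this gives
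\[
 \Prob\bigl(f_\lambda(Y(t))=1\text{ for some }t\le T\wedge\sigma_{ij}\bigr)\le\Prob(|Y(0)|\le2r)+Cr^{1/2}+C_r/\lambda .
\]
For fixed $\lambda$, we have $f_\lambda=1$ on $\{|y|<a\}$ once $a$ and $h$ are small. Let $\lambda\to\infty$ and then $r\to0$.

\emph{(ii)} Take $\lambda=\inf_{|y|\ge r}\exp(V(y))$, which is bounded below by a positive constant depending on $r$ but not on $h$. Then $f_\lambda=1$ on $\{|y|\ge r\}$, and so $|\dnabla_ef_\lambda|\le Chs_r$. We apply Dynkin's formula between the first time at which $|Y|<a$ and the next time at which $|Y|\ge r$, both truncated at $T\wedge\sigma_{ij}$. By \eqref{eq:super} and \eqref{eq:tree}, the probability in question is at most $\sup_{|y|<a}f_\lambda(y)+Cr^{1/2}$. The supremum tends to zero as $h\to0$ and then $a\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wellposed}]
\emph{Uniqueness.} Fix the Brownian paths and distinct initial positions. The drift is locally Lipschitz as long as the active particles are at distinct points. So any two solutions agree up to and including the first collision time, and by Definition~\ref{def:BC}(iii) no particle is removed earlier. By (ii), the particles that collide at this time form disjoint pairs of opposite sign at distinct points. By (ii) and (iii), exactly these pairs are removed. The remaining particles are at distinct points, and we repeat the argument at most $N/2$ times. This procedure is non-anticipating.

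\emph{Existence and convergence.} For the lattice system, write
\[
 X_i(t)=X_i(0)+\int_0^tA_i\dd s+\mathfrak m_i(t),\qquad A_i=\frac{\epsilon\nu_i}{h^2}\sum_ee\,\Bern(q^\calA_{i,e}).
\]
We have $|A_i|\le C(1+S^{\{i\}}_i)$ before $\tau_i$, and $A_i=0$ afterwards. For $1<\alpha<\frac{2d-1}{2d-2}$, the norm $\|s_1^\alpha\|_{p'}$ is bounded uniformly in $h$. Thus \eqref{eq:tree} gives $\E\int_0^T|A_i|^\alpha\dd t\le C$, and the drift terms are tight in the space of continuous paths.

The martingales $\mathfrak m_i$ have jumps of size $h$, and their components are mutually orthogonal. By \eqref{eq:outside} and \eqref{eq:tree}, each component has predictable quadratic variation $2\epsilon\nu_it+O(h)$ in $L^1(\Prob)$. By the martingale central limit theorem \cite[Theorem~7.1.4]{EK}, they converge jointly to $\sqrt{2\epsilon\nu_i}\,B_i$ with independent Brownian motions $B_i$. The limits are martingales for a filtration that contains the initial positions, so they are independent of these.

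Along a subsequence, the paths, the martingales, the lifetimes in $[0,\infty]$ and the matching of the removed particles converge jointly in law. By Skorokhod's theorem, we may assume almost sure convergence, locally uniform for the paths. Property (iii) of Definition~\ref{def:BC} passes to the limit. The limiting lifetimes are then positive, because the initial positions are distinct.

By \eqref{eq:tree} and Fatou's lemma, the limit satisfies
\begin{equation}\label{eq:integrable}
 \E\int_0^{T\wedge\tau_i\wedge\tau_j}|X_i-X_j|^{1-d}\,\Ind_{\{|X_i-X_j|<2\delta\}}\dd t\le C\delta^{1/2}.
\end{equation}
By \eqref{eq:rate-expansion}, $A_i=-\nu_iz_iE_i+O(W_i)+O_\delta(h)$ before $\tau_i$. Hence the limit satisfies (i) with $K_\delta$ in place of $\nabla g$, up to an error whose supremum over $[0,T]$ has expectation at most $C\delta^{1/2}$. Letting $\delta\to0$ and using \eqref{eq:integrable}, we obtain (i).

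For equal charges, (ii) follows from Lemma~\ref{lem:collisions}(i). For opposite charges, consider the event that they meet and are later at a distance greater than $r$, both before $T\wedge\tau_i\wedge\tau_j$. By Lemma~\ref{lem:collisions}(ii), it has probability at most $Cr^{1/2}$. These events increase as $r\downarrow0$, so all of them are null. A contact before $\tau_i\wedge\tau_j$ would therefore last for a positive time, which \eqref{eq:integrable} excludes. This proves (ii).

Every subsequential limit is thus a solution. By uniqueness, the whole family converges in law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:brownian}]
Let $D_N(T)$ and $D_{N,h}(T)$ denote $\sup_{t\le T}\|\mu_\pm(t)-c_\pm(t)\|_{\rm BL}$ for \eqref{eq:BC} and \eqref{eq:LC}, respectively. In the almost sure representation above, the empirical measures converge at every time that is not a lifetime. By right-continuity, $D_N(T)\le\liminf_{h\to0}D_{N,h}(T+1)$. Given $a>0$, Fatou's lemma lets us choose $h_N$ with $G_{h_N}(0)\ge N^2$ and
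\[
 \Prob\bigl(D_N(T)>a\bigr)\le\Prob\bigl(D_{N,h_N}(T+1)>a\bigr)+\frac1N .
\]
The sequence $h_N$ satisfies \eqref{ass:mesh} with $\beta=\infty$, and $k_\infty=\nu_++\nu_-$. By Theorem~\ref{th:lattice}, the right-hand side tends to zero.
\end{proof}

\appendix

\section{Well-Posedness of the Limit System}\label{app:pde}

The following result is standard. We include the argument because we need uniqueness in the class of Section~\ref{sec:main}.

\begin{proposition}\label{prop:pde}
Let $k\ge\nu_++\nu_-$, and let $c^0_\pm\in L^1\cap L^\infty$ be non-negative. Then \eqref{eq:DDR} has a global non-negative solution $c_\pm\in C([0,\infty);L^1)$ with $\|c_\pm(t)\|_r\le\|c^0_\pm\|_r$ for $r\in\{1,\infty\}$. For every $T>0$, it is the only solution in $L^\infty(0,T;L^1\cap L^p)$.
\end{proposition}
\begin{proof}
Let $r\in\{p,\infty\}$, $\calY_r=L^1\cap L^r$ and $P^\pm_t=\exp(t\epsilon\nu_\pm\Delta)$. Since $r>d$, we have $\|\nabla g*f\|_\infty\le C\|f\|_{\calY_r}$. A product of two functions in $\calY_r$ lies in $L^1\cap L^{r/2}$. The smoothing estimates for the heat semigroup therefore give
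\[
 \bigl\|P^\pm_t\Div\bigl(f\,\nabla g*\tilde f\bigr)\bigr\|_{\calY_r}+\bigl\|P^\pm_t(f\tilde f)\bigr\|_{\calY_r}\le C(1+t^{-1/2})\|f\|_{\calY_r}\|\tilde f\|_{\calY_r}.
\]
By uniqueness for the linear heat equation, \eqref{eq:weak} is equivalent in $L^\infty(0,T;\calY_r)$ to
\[
 c_\pm(t)=P^\pm_tc^0_\pm+\int_0^tP^\pm_{t-s}\bigl(\pm\nu_\pm\Div(c_\pm\nabla U)-kc_+c_-\bigr)\dd s .
\]
Gr\"onwall's lemma with $r=p$ gives uniqueness. The contraction principle with $r=\infty$ gives a solution, continuous in $L^1$, on a time interval whose length depends only on $\|c^0_\pm\|_{\calY_\infty}$.

Since $c_\pm\nabla U$ and $c_+c_-$ are square integrable, this solution lies in $L^2_tH^1_x$. It satisfies
\[
 \partial_tc_\pm=\epsilon\nu_\pm\Delta c_\pm\pm\nu_\pm\nabla U\cdot\nabla c_\pm-\bigl(\nu_\pm c_\pm+(k-\nu_\pm)c_\mp\bigr)c_\pm ,
\]
which we read as a linear equation with bounded coefficients. The weak maximum principle gives $c_\pm\ge0$. The last bracket is then non-negative, so $\|c_\pm(t)\|_\infty$ does not increase. The masses do not increase either, and the solution extends to all times.
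\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS} L.~Ambrosio, E.~Mainini, and S.~Serfaty. Gradient flow of the Chapman--Rubinstein--Schatzman model for signed vortices. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 28, 2011.

\bibitem{BDJ} D.~Bresch, M.~Duerinckx, and P.-E.~Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

\bibitem{BJS} D.~Bresch, P.-E.~Jabin, and J.~Soler. A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. \emph{Anal. PDE}, 18, 2025.

\bibitem{BJW} D.~Bresch, P.-E.~Jabin, and Z.~Wang. Mean field limit and quantitative estimates with singular attractive kernels. \emph{Duke Math. J.}, 172, 2023.

\bibitem{CGH} J.~A.~Carrillo, S.~Guo, and A.~Holzinger. Propagation of chaos for multi-species moderately interacting particle systems up to Newtonian singularity. arXiv:2501.03087.

\bibitem{CH} C.~Chainais-Hillairet and M.~Herda. Large-time behaviour of a family of finite volume schemes for boundary-driven convection-diffusion equations. \emph{IMA J. Numer. Anal.}, 40, 2020.

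\bibitem{Debye} P.~Debye. Reaction rates in ionic solutions. \emph{Trans. Electrochem. Soc.}, 82, 1942.

\bibitem{EK} S.~N.~Ethier and T.~G.~Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{EFG} R.~Eymard, J.~Fuhrmann, and K.~G\"artner. A finite volume scheme for nonlinear parabolic equations derived from one-dimensional local Dirichlet problems. \emph{Numer. Math.}, 102, 2006.

\bibitem{FJ} N.~Fournier and B.~Jourdain. Stochastic particle approximation of the Keller--Segel equation and two-dimensional generalization of Bessel processes. \emph{Ann. Appl. Probab.}, 27, 2017.

\bibitem{GMPS} A.~Garroni, P.~van Meurs, M.~A.~Peletier, and L.~Scardia. Convergence and non-convergence of many-particle evolutions with multiple signs. \emph{Arch. Ration. Mech. Anal.}, 235, 2020.

\bibitem{HR} A.~Hammond and F.~Rezakhanlou. The kinetic limit of a system of coagulating Brownian particles. \emph{Arch. Ration. Mech. Anal.}, 185, 2007.

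\bibitem{HST} A.~Hraivoronska, A.~Schlichting, and O.~Tse. Variational convergence of the Scharfetter--Gummel scheme to the aggregation-diffusion equation and vanishing diffusion limit. arXiv:2306.02226.

\bibitem{LangNguyen} R.~Lang and X.~X.~Nguyen. Smoluchowski's theory of coagulation in colloids holds rigorously in the Boltzmann--Grad limit. \emph{Z. Wahrsch. Verw. Gebiete}, 54, 1980.

\bibitem{Langevin} P.~Langevin. Recombinaison et mobilit\'es des ions dans les gaz. \emph{Ann. Chim. Phys.}, 28, 1903.

\bibitem{LL} G.~F.~Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem{LP} D.~Lazarovici and P.~Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.}, 225, 2017.

\bibitem{LiLiu} L.~Li and J.-G.~Liu. On the propagation of chaos for three-dimensional Coulomb Brownian particles. arXiv:2611.04495.

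\bibitem{MPP} P.~van Meurs, M.~A.~Peletier, and N.~Po\v{z}\'ar. Discrete-to-continuum convergence of charged particles in 1D with annihilation. \emph{Arch. Ration. Mech. Anal.}, 246, 2022.

\bibitem{MPS} P.~van Meurs, M.~A.~Peletier, and T.~Slangen. Global existence and mean-field limit for a stochastic interacting particle system of signed Coulomb charges. arXiv:2410.15855.

\bibitem{NguyenSerfaty} Q.~H.~Nguyen and S.~Serfaty. Singular mean-field limits via a multiscale mollification metric. arXiv:2607.10686.

\bibitem{Onsager} L.~Onsager. Initial recombination of ions. \emph{Phys. Rev.}, 54, 1938.

\bibitem{SG} D.~L.~Scharfetter and H.~K.~Gummel. Large-signal analysis of a silicon Read diode oscillator. \emph{IEEE Trans. Electron Devices}, 16, 1969.

\bibitem{Serfaty} S.~Serfaty. Mean field limit for Coulomb-type flows. With an appendix by M.~Duerinckx and S.~Serfaty. \emph{Duke Math. J.}, 169, 2020.

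\bibitem{Sznitman} A.-S.~Sznitman. Propagation of chaos for a system of annihilating Brownian spheres. \emph{Comm. Pure Appl. Math.}, 40, 1987.

\bibitem{WangZhao} Z.~Wang and X.~Zhao. Uniform partition-function estimates for Coulomb modulated energy at all positive temperatures. arXiv:2609.00867.

\end{thebibliography}

\end{document}
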